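\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{Pro}{Proposition}[subsection]
\newtheorem{Le}[Pro]{Lemma}
\newtheorem{Th}[Pro]{Theorem}
\newtheorem{Co}[Pro]{Corollary}
\theoremstyle{definition}
\newtheorem{De}[Pro]{Definition}
\theoremstyle{remark}
\newtheorem{Exm}[Pro]{Example}
\newtheorem{Rem}[Pro]{Remark}

\newcommand{\ox}{\otimes}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Infinitesimal group schemes and jet schemes]
{Infinitesimal group schemes\\ and jet schemes}
\author{Claude}
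\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Chevalley--Eilenberg algebra for infinitesimal group schemes of arbitrary height. It is the finitely generated commutative algebra of functions on a jet scheme, with an explicit $p$-differential. It computes cohomology in all degrees and with all coefficients. We apply it to functor cohomology, and to the cohomology of Frobenius twists with no restriction on the rank.
\end{abstract}
\maketitle

\section{Introduction}

The cohomology of a Lie algebra $\lie$ is governed by one small object, the Chevalley--Eilenberg algebra $\Lambda(\lie^\vee)$. A representation of $\lie$ on $M$ amounts to a differential on $M\ox\Lambda(\lie^\vee)$, and this differential computes $\HH^*(\lie,M)$. In characteristic $p$, the Lie algebra of an algebraic group $G$ must be replaced by the sequence of its Frobenius kernels $G_r$, and one is led to arbitrary infinitesimal group schemes. In height one there are the resolutions of May \cite{may} and Priddy \cite{priddy}. In greater height we know of no comparable complex in the literature. One has the cobar complex, which grows exponentially, and spectral sequences with unknown differentials.

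Strict polynomial functors were invented to get round this difficulty. Friedlander and Suslin \cite{FS} used them to construct universal classes in the cohomology of Frobenius twists, and deduced that the cohomology of a finite group scheme is finitely generated. With the same classes, Suslin, Friedlander and Bendel \cite{SFB1,SFB2} showed that $\HH^*(G_r,k)$ agrees, up to nilpotents and $p$-th roots, with the algebra of functions on the scheme of homomorphisms from $\mathbb G_{a(r)}$ to $G$. The study of twists was continued in \cite{FFSS} and by Cha\l upnik \cite{chal}, whose formulae were made natural by Franjou and Pirashvili \cite{FP}. It was completed, for functors, by Cha\l upnik and Touz\'e \cite{chal2,touze2}. These results apply to groups of large rank. In a fixed rank, the problem leads back to the cohomology of $G_r$, see \cite[\S 3.1]{survey}.

\medskip
We show here that the approximation of Suslin, Friedlander and Bendel becomes an exact formula if homomorphisms are replaced by \emph{all pointed maps of schemes}. Put $q=p^r$ and $s=p^{r-1}$. The pointed maps from $\mathbb G_{a(r)}$ to $G$ form the scheme $J$ of jets $f(z)$ modulo $z^q$ with $f(0)=1$. For $GL_n$, it is the affine space of matrices
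\[
f(z)=1+X_1z+\cdots+X_{q-1}z^{q-1}.
\]
Rescaling $z$ grades the algebra $k[J]$ by a weight. For a function $\varphi$ on $J$ with values in a $G_r$-module $M$, put
\[
(d\varphi)(f)=\text{ the coefficient of $t^s$ in }\ f(t)\cdot\varphi\bigl(f(t)^{-1}f(t+z)\bigr).
\]
Then $d^p=0$, and our main result (Theorem \ref{main:Th}) reads:
\[
\begin{aligned}
\HH^{2i}(G_r,M)&\cong \Ker d/\Img d^{p-1}&&\text{in weight } iq,\\
\HH^{2i+1}(G_r,M)&\cong \Ker d^{p-1}/\Img d&&\text{in weight } iq+s.
\end{aligned}
\]
It holds for every affine group scheme $G$ of finite type, hence for every infinitesimal group scheme, and for all $p$, $r$ and $M$. The operator $d$ is part of an action of $\mathbb G_{a(r)}$ on $J$. From this action one also recovers the cohomology \emph{ring} (Theorem \ref{ring:Th}) and the tensor category of representations (Theorem \ref{equivalence:Th}).

The proof uses no universal class. Finite generation for infinitesimal group schemes becomes a consequence of the fact that $d$ commutes with multiplication by $q$-th powers. We also obtain a complex for the cohomology of Frobenius twists of modules with a good filtration, valid in every rank (Theorem \ref{twist:Th}). These theorems express Betti numbers through ranks of explicit matrices. They do not give Poincar\'e series in closed form, and they do not cover ordinary finite groups.

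\medskip
The closest earlier construction is due to Troesch \cite{troesch}, see also \cite[\S 9]{touze1}. He resolves twisted symmetric powers by a $p$-differential on the symmetric algebra of $p^r$ copies of a vector space, and we borrow from him the idea of such a resolution. That symmetric algebra is the algebra of jets on a vector space, and for $r=1$ our differential on it is his, up to rescaling. What is added here is a differential which is independent of coordinates, and is therefore compatible with any group law, together with an acyclicity theorem for jets on infinitesimal group schemes. The restriction of $d$ to the fixed points of $J$ is the universal $p$-nilpotent operator of Friedlander and Pevtsova \cite{FPev}. Our use of fixed points is modelled on the localization theorem in equivariant cohomology \cite{quillen}.

\medskip
Section \ref{jets:section} proves the acyclicity theorem. Section \ref{groups:section} derives the three theorems on infinitesimal group schemes. Section \ref{functor:section} treats Frobenius twists and strict polynomial functors, and begins with an account of what was known. Standard facts on $p$-differentials and on good filtrations are gathered in an appendix.

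\medskip
{\sc Notations.} Throughout, $k$ is a field of characteristic $p>0$, and $r\geq1$ is an integer. We put $q=p^r$ and $s=p^{r-1}$. Schemes are affine and of finite type over $k$. For a group scheme $G$, a $G$-module is a $k[G]$-comodule. When $G$ is finite, $kG$ is the algebra dual to $k[G]$. A group scheme is \emph{infinitesimal of height $\leq r$} if $a^q=0$ for all $a$ in the augmentation ideal of $k[G]$. We write $A$ for $\mathbb G_{a(r)}=\Spec k[t]/(t^q)$.

\section{Jet schemes}\label{jets:section}

\subsection{Representations of $A$ as complexes}
An action of $A$ on a vector space $X$ is given by operators $\partial_j$:
\[
t\cdot x=\sum_{0\leq j<q}\partial_j(x)\,t^j .
\]
They form a basis of the algebra
\[
kA=k[\partial_1,\partial_p,\dots,\partial_s]/(\partial_1^p,\partial_p^p,\dots,\partial_s^p),
\]
and $\partial_j$ acts on a tensor product as $\sum_i\partial_i\ox\partial_{j-i}$. We single out the last generator:
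\[
d:=\partial_s,\qquad d^p=0 .
\]
An $A$-module is \emph{$d$-free} if it is free over $k[d]/(d^p)$. The elementary properties of this notion are listed in Lemma \ref{free:Le}, and we use them freely.

\begin{De}
A \emph{graded $A$-module} is an $A$-module $X=\bigoplus_{w\geq0}X_w$ such that $\partial_j(X_w)\subset X_{w+j}$. We call $w$ the \emph{weight}. We let $C(X)$ be the cochain complex
\[
X_0\xrightarrow{\ d\ }X_s\xrightarrow{\ d^{p-1}}X_q\xrightarrow{\ d\ }X_{q+s}\xrightarrow{\ d^{p-1}}X_{2q}\longrightarrow\cdots
\]
with $X_0$ in degree zero, and we let $\HH^*_d(X)$ be its cohomology.
\end{De}

The functor $C$ is exact. Since there are no negative weights, $\HH^*_d(X)=0$ when $X$ is $d$-free.

\subsection{Actions without fixed points}
An $A$-algebra is a commutative algebra $B$ on which $A$ acts by automorphisms. Because $t^q=0$, all $q$-th powers in $B$ are invariant. In particular, the action extends to any localization of $B$. An \emph{equivariant} $B$-module is a $B$-module $N$ with an action of $A$ such that $B\ox N\to N$ is $A$-linear.

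\begin{Pro}\label{fixed:Pro}
Assume that $k$ is algebraically closed. Let $B$ be a finitely generated $A$-algebra in which no maximal ideal is $A$-stable. Then every finitely generated equivariant $B$-module $N$ is $d$-free.
\end{Pro}
\begin{proof}
Suppose first that $N$ is finite dimensional. Using a composition series, we may assume that it is simple as an equivariant module. Choose a maximal ideal $\mm$ such that $\mm N\neq N$. The orbit map
\[
B\to k[t]/(t^q),\qquad b\mapsto\sum_j(\partial_jb\bmod\mm)\,t^j
\]
is a morphism of $A$-algebras, for the translation action on the target. Its kernel $I$ is an $A$-stable ideal contained in $\mm$. By simplicity $IN=0$, so $N$ is an equivariant module over the image $D\cong B/I$.

Since $\mm$ is not stable, $D\neq k$. The group scheme $A$ is unipotent, so $D/k$ has a nonzero invariant. Represent it by a polynomial $c$ in $D$ with $c(0)=0$. Invariance means that $c(t+t')=c(t)+c(t')$, so $c$ is a nonzero linear combination of $t,t^p,\dots,t^s$. A suitable power $c^{p^i}$ is then a nonzero scalar multiple of $t^s$. Thus $y=t^s$ belongs to $D$.

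We have $\partial_j y=0$ for $0<j<s$, and $dy=1$. The operators $d$ and $y$ on $N$ therefore satisfy
\[
d^p=y^p=0,\qquad dy-yd=1 .
\]
These relations present the matrix algebra $\End(k[y]/(y^p))$, with $d$ acting as the derivative. Hence $N$ is a sum of copies of $k[y]/(y^p)$, and it is $d$-free.

In general, let $S$ be the subalgebra of $B$ generated by $q$-th powers. It is finitely generated and consists of invariants, and $N$ is a finite $S$-module. Let $n$ be an element of $N$ with $dn=0$. For every maximal ideal $\nn$ of $S$ and every $i$, the equivariant module $N/\nn^iN$ is finite dimensional, hence $d$-free. So the class of $n$ in the finite $S$-module $Q=N/d^{p-1}N$ lies in $\bigcap_i\nn^iQ$. By Krull's intersection theorem, it vanishes in every $Q_\nn$, hence in $Q$. This proves that $\Ker d=\Img d^{p-1}$.
\end{proof}

\subsection{The translation action on jets}
For a scheme $X$, let $LX$ be the scheme of maps from $A$ to $X$. Its points in a $k$-algebra $R$ are given by
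\[
LX(R)=X\bigl(R[z]/(z^q)\bigr).
\]
Each coordinate $y$ on $X$ gives coordinates $y_0,\dots,y_{q-1}$ on $LX$, by $y(f(z))=\sum y_j(f)z^j$. Equations for $LX$ are obtained by expanding those of $X$ in powers of $z$. The functor $L$ commutes with products and with extension of the field.

The group scheme $A$ acts on functions on $LX$ by translation of the source:
\[
(t\cdot\Phi)(f)=\Phi\bigl(f(z+t)\bigr).
\]
We say that $\Phi$ has weight $w$ if $\Phi(f(\lambda z))=\lambda^w\Phi(f)$ identically. This makes $k[LX]$ a graded $A$-algebra, naturally in $X$. In coordinates, $y_j$ has weight $j$, and
\begin{equation}\label{coordinates:eq}
\partial_i(y_j)=\binom{i+j}{i}\,y_{i+j},
\end{equation}
where $y_j=0$ for $j\geq q$.

\begin{Pro}\label{truncated:Pro}
Let $e$ be a divisor of $q$, and let $X=\Spec k[y]/(y^e)$. For every $n>0$, the homogeneous polynomials of degree $n$ in $y_0,\dots,y_{q-1}$ form a $d$-free submodule of $k[LX]$.
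\end{Pro}
\begin{proof}
We may assume that $k$ is algebraically closed and that $e>1$. In this proof, every $y_j$ has degree one. By \eqref{coordinates:eq}, the action of $A$ preserves the degree.

Put $m=q/e$. Since $(\sum y_jz^j)^e=\sum y_j^ez^{je}$, the algebra $B=k[LX]$ is
\[
B=k[y_0,\dots,y_{m-1}]/(y_0^e,\dots,y_{m-1}^e)\ \ox\ k[y_m,\dots,y_{q-1}].
\]
Consider the \v Cech complex on the last $q-m$ variables:
\begin{equation}\label{cech:eq}
0\to B\to\bigoplus_{m\leq j<q}B[y_j^{-1}]\to\cdots\to B[(y_m\cdots y_{q-1})^{-1}]\to0 .
\end{equation}
It is a complex of $A$-modules, and it is exact except at the last term. The cohomology there is spanned by monomials in which $y_0,\dots,y_{m-1}$ have exponents smaller than $e$, and $y_m,\dots,y_{q-1}$ have negative exponents. The degree of such a monomial is at most
\[
m(e-1)-(q-m)=0 .
\]
So \eqref{cech:eq} is exact in each degree $n>0$.

An $A$-stable maximal ideal of a localization of $B$ contains $y_0-c$ for some scalar $c$. It then contains $\partial_j(y_0-c)=y_j$ for all $j>0$. Hence the localizations which follow $B$ in \eqref{cech:eq} have no such ideal. By Proposition \ref{fixed:Pro} they are $d$-free, and so are their summands of degree $n$. The degree $n$ part of $B$ thus has a finite resolution by $d$-free modules, and it is $d$-free.
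\end{proof}

\subsection{Acyclicity}
We use the following structure theorem \cite[14.4]{waterhouse}: over a perfect field, the algebra of functions on an infinitesimal group scheme is a tensor product of algebras $k[y]/(y^e)$, where each $e$ is a power of $p$.

\begin{Th}\label{acyclic:Th}
Let $G$ be an infinitesimal group scheme of height $\leq r$, and let $\mm$ be the ideal of $k[LG]$ which defines the constant map $1$.
\begin{enumerate}
\item The $A$-modules $\mm$ and $\mm^n/\mm^{n+1}$, $n\geq1$, are $d$-free.
\item The complex $C(k[LG])$ is a resolution of $k$.
\end{enumerate}
\end{Th}
\begin{proof}
We may assume that $k$ is perfect. As a scheme, $G$ is then a product of schemes $\Spec k[y]/(y^e)$, and each $e$ divides $q$ because of the height. So the $A$-algebra $k[LG]$ is a tensor product of algebras as in Proposition \ref{truncated:Pro}. It is graded by the total degree in the coordinates. Each component of positive degree is a sum of tensor products with at least one $d$-free factor, hence it is $d$-free. These components are isomorphic to the $\mm^n/\mm^{n+1}$, and their sum is $\mm$. This proves (1), and (2) follows since $k[LG]=k\oplus\mm$.
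\end{proof}

\section{Application to infinitesimal group schemes}\label{groups:section}

\subsection{The scheme of pointed jets}\label{pointed:section}
Let $G$ be any group scheme. Let $J=J(G)$ be the closed subscheme of $LG$ defined by $f(0)=1$. The algebra $k[J]$ is generated by finitely many elements of weights $1,\dots,q-1$. A pointed jet sends the augmentation ideal of $k[G]$ into the ideal $(z)$, whose $q$-th power is zero. Therefore
\[
J(G)=J(G_r).
\]

The group $G$ acts on $LG$ by left multiplication by constant maps. This action preserves weights and commutes with that of $A$. It is free, since
\begin{equation}\label{torsor:eq}
G\times J\to LG,\qquad(g,f)\mapsto gf
\end{equation}
is an isomorphism.

For a $G$-module $M$, the space $(M\ox k[LG])^G$ consists of the functions $\Phi:LG\to M$ such that $\Phi(gf)=g\Phi(f)$. Restriction to $J$ gives an isomorphism
\begin{equation}\label{invariants:eq}
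(M\ox k[LG])^G\cong M\ox k[J].
\end{equation}
Thus $M\ox k[J]$ is a graded $A$-module, with $M$ in weight zero. Writing $f(t+z)$ as the product of $f(t)$ and a pointed jet, one finds the action:
\begin{equation}\label{action:eq}
(t\cdot\varphi)(f)=f(t)\cdot\varphi\bigl(f(t)^{-1}f(t+z)\bigr).
\end{equation}
In particular, $k[J]$ is a graded $A$-algebra and $M\ox k[J]$ is an equivariant module over it. The operator $d$ is the one described in the introduction.

\subsection{The relation between jets and cohomology}
\begin{Th}\label{main:Th}
For every group scheme $G$ and every $G_r$-module $M$, there is an isomorphism, natural in $G$ and in $M$:
\[
\HH^*(G_r,M)\cong\HH^*_d\bigl(M\ox k[J(G)]\bigr).
\]
\end{Th}
\begin{proof}
We may assume that $G=G_r$. By Theorem \ref{acyclic:Th}, the complex $M\ox C(k[LG])$ is a resolution of the $G$-module $M$. By \eqref{torsor:eq}, each of its terms is a sum of copies of $M\ox k[G]$, so the resolution is injective. By \eqref{invariants:eq}, its subcomplex of invariants is $C(M\ox k[J])$.
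\end{proof}

\begin{Exm}
For $G=GL_n$, the algebra $k[J]$ is polynomial on the entries of $q-1$ matrices $X_j$ of weight $j$. If $r=1$, the operator $d$ is the derivation given by
\[
dX_j=(j+1)X_{j+1}-X_1X_j\qquad(X_p=0).
\]
If moreover $p=2$, this is the symmetric algebra on $\mathfrak{gl}_n^\vee$ with $dX=X^2$, that is, the Koszul complex of the restricted Lie algebra \cite{priddy}.
\end{Exm}

\begin{Exm}\label{height two:Exm}
Take $p=2$, $r=2$ and $G=\mathbb G_a$. Then $k[J]=k[y_1,y_2,y_3]$, with
\[
t\cdot y_1=y_1+y_3t^2,\qquad t\cdot y_2=y_2+y_3t,\qquad t\cdot y_3=y_3 .
\]
Here $d$ takes the coefficient of $t^2$. One finds the basis $y_1^2,\ y_2$ of $\HH^1$, and the basis $y_1^4,\ y_1^2y_2,\ y_2^2+y_1y_3$ of $\HH^2$. This agrees with the known cohomology, which is polynomial on two classes of degree one.
\end{Exm}

\begin{Rem}
A jet is fixed by $A$ exactly when $f(t+z)=f(t)f(z)$. So the fixed subscheme of $J$ is the scheme of one-parameter subgroups of \cite{SFB1}. On this subscheme, $d$ is multiplication by the coefficient of $t^s$ in $f(t)$, which is the operator of \cite{FPev}. Theorem \ref{main:Th} says that this operator computes cohomology once it is extended to all of $J$.
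\end{Rem}

\subsection{Products}
For the rest of Section \ref{groups:section}, $G$ is infinitesimal of height $\leq r$. When $r>1$, the operator $d$ is not a derivation. In Example \ref{height two:Exm}, the square of the cocycle $y_2$ is not a cocycle. This difficulty does not arise for $A$-invariant cocycles.

\begin{Pro}\label{invariant:Pro}
Let $a$ be an element of $k[J]^A$ of weight $iq$, and let $[a]$ be its class in $\HH^{2i}(G,k)$. Multiplication by $a$ on $M\ox k[J]$ induces the cup product with $[a]$ on $\HH^*(G,M)$.
\end{Pro}
\begin{proof}
View $a$ as a function on $LG$ which is invariant under $G\times A$. Multiplication by $a$ is then a $G$-linear endomorphism of degree $2i$ of the injective resolution $C(k[LG])$. It sends $1$ to $a$, so it represents $[a]$ in $\Ext_G^{2i}(k,k)$. Its tensor product with the identity of $M$ induces the cup product.
\end{proof}

We recover the infinitesimal case of the theorem of Friedlander and Suslin.

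\begin{Co}[\cite{FS}]
The algebra $\HH^*(G,k)$ is finitely generated, and $\HH^*(G,M)$ is a finite module over it when $M$ is finite dimensional.
\end{Co}
\begin{proof}
The $q$-th powers generate a finitely generated subalgebra $S$ of $k[J]^A$, and $C(M\ox k[J])$ is a finite $S$-module with an $S$-linear differential. Apply Proposition \ref{invariant:Pro}.
\end{proof}

To describe the whole ring, we use the cohomology of $A$. The algebra $\HH^*(A,k)$ is a tensor product of $r$ factors, one for each generator $\partial_{p^{i-1}}$ of $kA$. The $i$-th factor is $\Lambda(\lambda_i)\ox k[x_i]$ for odd $p$, and it is $k[\lambda_i]$ with $x_i=\lambda_i^2$ for $p=2$. The cohomology of a graded $A$-module inherits a weight, which is additive under products. The class $\lambda_i$ has degree $1$ and weight $-p^{i-1}$, and the class $x_i$ has degree $2$ and weight $-p^i$. Let
\[
\varepsilon:\HH^*(A,k)\to k
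\]
be the algebra map which sends $x_r$ to $1$, and $x_i$ to $0$ for $i<r$. It kills all the $\lambda_i$, except that $\varepsilon(\lambda_r)=1$ when $p=2$.

\begin{Th}\label{ring:Th}
\begin{enumerate}
\item There is a natural isomorphism, compatible with cup products:
\[
\HH^*(G,M)\ox\HH^*(A,k)[x_r^{-1}]\ \cong\ \HH^*\bigl(A,M\ox k[J]\bigr)[x_r^{-1}].
\]
\item There is a natural isomorphism of graded algebras
\[
\HH^*(G,k)\ \cong\ \HH^*(A,k[J])\big/(\Ker\varepsilon),
\]
where, on the right, a class of degree $n$ and weight $w$ is placed in degree $n+2w/q$.
\end{enumerate}
\end{Th}
\begin{proof}
Let $A$ act trivially on $M$, and consider the exact sequence of graded $G\times A$-modules
\[
0\to M\to M\ox k[LG]\to X\to0 .
\]
The cohomology of the first term is $\HH^*(G,M)\ox\HH^*(A,k)$. The second term is $G$-injective, so inflation identifies its cohomology with $\HH^*(A,M\ox k[J])$. The resulting map between the two respects products, degrees and weights. For (1), it remains to show that every class in $\HH^*(G\times A,X)$ is killed by a power of $x_r$.

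Write $kG\ox kA=R\ox k[d]/(d^p)$, where $R$ is generated by $kG$ and by the $\partial_{p^i}$ with $p^i<s$. By Theorem \ref{acyclic:Th}, the module $X$ is $d$-free, that is, injective over $k[d]/(d^p)$. The change of rings spectral sequence gives
\[
\HH^n(G\times A,X)\cong\Ext^n_R\bigl(k,\Ker(d:X\to X)\bigr).
\]
In the periodic resolution of $k$ over $k[\partial_{p^i}]/(\partial_{p^i}^p)$, the generator of degree $2j$ has weight $jp^{i+1}$, and that of degree $2j+1$ has weight $jp^{i+1}+p^i$. The algebra $kG$ lies in weight zero. Taking tensor products, we get a resolution of $k$ by finitely generated graded projective $R$-modules, whose $n$-th term is generated in weights at most $ns/2$. Since $X$ has no negative weights, every weight of $\HH^n(G\times A,X)$ is at least $-ns/2$.

Now let $\xi$ have degree $n$ and weight $w$. If $x_r^N\xi\neq0$, then
\[
w-Nq\geq-ns/2-Ns .
\]
As $q>s$, this fails for large $N$. This proves (1).

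For (2), take $M=k$ and divide both sides of (1) by the ideal generated by $\Ker\varepsilon$. This ideal contains $x_r-1$, so inverting $x_r$ has no effect on the quotients. It is homogeneous for the grading $n+2w/q$, and this grading is the usual one on $\HH^*(G,k)$.
\end{proof}

\subsection{The relation between jets and representations}
Let $\sE(G)$ be the category of graded equivariant $k[J]$-modules which are free on finitely many generators of weight zero. Morphisms preserve weights, and the tensor product is taken over $k[J]$. The next result completes the analogy with the Chevalley--Eilenberg algebra.

\begin{Th}\label{equivalence:Th}
The functor $M\mapsto M\ox k[J]$ is an equivalence of symmetric monoidal categories, from finite dimensional $G$-modules to $\sE(G)$.
\end{Th}
\begin{proof}
The functor is symmetric monoidal by \eqref{action:eq}. We construct an inverse. Identify $k[J]$ with $k[LG]^G$, and for $E$ in $\sE(G)$ put
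\[
\tilde E=k[LG]\ox_{k[J]}E,\qquad M(E)=\Ker(d:\tilde E_0\to\tilde E_s).
\]
The group $G\times A$ acts on $\tilde E$, so $M(E)$ is a $G$-module. By \eqref{torsor:eq}, we have $\tilde E^G=E$. If $E=M\ox k[J]$, then $\tilde E\cong M\ox k[LG]$, and $M(E)\cong M$ by Theorem \ref{acyclic:Th}.

Now let $E$ be arbitrary. With $\mm$ as in Theorem \ref{acyclic:Th}, put $\bar E=\tilde E/\mm\tilde E$. It is concentrated in weight zero. Since $k[G]$ is local and finite dimensional, the $\mm$-adic filtration of $\tilde E$ is finite in each weight. Its layers are the modules $\bar E\ox\mm^n/\mm^{n+1}$, which are $d$-free for $n\geq1$. Hence $\Ker d=\Img d^{p-1}$ on $\mm\tilde E$, weight by weight, and $\mm\tilde E$ is $d$-free. This has two consequences.

First, $\HH^*_d(\tilde E)\cong\HH^*_d(\bar E)$, so $M(E)\to\bar E$ is an isomorphism. Second, $d$ is injective on $\tilde E_j=(\mm\tilde E)_j$ for $0<j<s$, because the image of $d^{p-1}$ is zero in these weights. Since $\partial_j$ commutes with $d$, it follows that $\partial_j$ kills $M(E)$ for $0<j\leq s$. So $A$ acts trivially on $M(E)$.

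The multiplication map $M(E)\ox k[LG]\to\tilde E$ is $G\times A$-linear. It is bijective on the layers of the $\mm$-adic filtrations, hence bijective. Taking $G$-invariants yields a natural isomorphism $M(E)\ox k[J]\cong E$.
\end{proof}

\section{Application to functor cohomology}\label{functor:section}

\subsection{Introduction}
Let $G$ be a split reductive group. For a $G$-module $M$, let $M^{(r)}$ be its pull-back along the $r$-th power of the Frobenius endomorphism. The problem of computing $\HH^*(G,M^{(r)})$ is surveyed in \cite{survey}. Two general answers are recorded there.

The first concerns large rank. In the category $\sP$ of strict polynomial functors, Franjou and Pirashvili \cite{FP} describe $\Ext^*_\sP(F^{(r)},F'^{(r)})$ by a natural spectral sequence, and an exact formula is proved in \cite{chal2,touze2}. By \cite[Corollary 3.13]{FS}, these are $\Ext$-groups for $GL_n$ when $n$ is at least the degree of the twisted functors. This bound grows like $p^r$. The second answer, due to Andersen and Jantzen \cite{AJ} and to Friedlander and Parshall \cite{FPar}, concerns $r=1$ and primes greater than the Coxeter number. For $M$ with a good filtration, it expresses $\HH^*(G,M^{(1)})$ through covariants on the nilpotent cone.

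We show that covariants on the jet scheme play this role for every $r$. For $GL_n$, there is no condition on $n$ or on $p$.

\subsection{Frobenius twists in every rank}
Let $G$ be either $GL_n$, or a split simply connected semisimple group for which $p$ is good. It acts on $J=J(G)$ by conjugation. Let $\St$ be the $r$-th Steinberg module. It serves to undo a twist, as in the Frobenius contraction of Gros and Kaneda \cite{GK}.

\begin{Th}\label{twist:Th}
Let $M$ and $N$ be finite dimensional $G$-modules with a good filtration. There is a natural isomorphism
\[
\HH^*(G,M^{(r)}\ox N)\cong\HH^*_d\Bigl(\bigl(\End(\St)\ox M^{(r)}\ox N\ox k[J]\bigr)^G\Bigr),
\]
where $d$ acts on $N\ox k[J]$ by \eqref{action:eq}.
\end{Th}
\begin{proof}
Let $G\times G$ act on $LG$ by left and right multiplication. Then $C(k[LG])$ is a complex of $G\times G$-modules. By \eqref{torsor:eq} for $G$ and for $G_r$, the multiplication $G\times LG_r\to LG$ induces an isomorphism of graded $A$-modules
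\[
k[LG]\cong(k[G]\ox k[LG_r])^{G_r}.
\]
By Theorem \ref{main:Th}, the cohomology of $C(k[LG])$ is therefore $\HH^*(G_r,k[G])$. As $k[G]$ is $G_r$-injective, this complex is a resolution of $k[G]^{G_r}=k[G]^{(r)}$.

Put $P=\End(\St)\ox M^{(r)}$. Let the first factor of $G\times G$ act on $N$, and the second on $P$. We compute
\begin{equation}\label{double:eq}
\HH^*\bigl(G\times G,\ N\ox P\ox k[G]^{(r)}\bigr)
\end{equation}
in two ways, using the facts recalled in \S\ref{good:appendix}.

Start with the second factor. The $G_r$-cohomology of $\End(\St)$ is $k$ in degree zero, so the Lyndon--Hochschild--Serre spectral sequence gives
\[
\HH^*\bigl(G,P\ox k[G]^{(r)}\bigr)\cong\HH^*(G,M\ox k[G])=M .
\]
The first factor acts on this space as on $M^{(r)}$. Hence \eqref{double:eq} is isomorphic to $\HH^*(G,M^{(r)}\ox N)$.

Next, use the resolution $N\ox P\ox C(k[LG])$. By \eqref{torsor:eq}, its terms are injective for the first factor. By \eqref{invariants:eq}, the invariants of this factor form the complex $P\ox C(N\ox k[J])$. The identity $\Phi(fg)=g\Phi(g^{-1}fg)$ shows that the second factor acts on it diagonally, through conjugation on $J$. It remains to see that
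\[
P\ox N\ox k[J]_w\cong(\St^\vee\ox M^{(r)})\ox\St\ox N\ox k[J]_w
\]
has no higher $G$-cohomology.

The scheme $J$ is smooth, and its tangent space at the constant jet is $\lie^{\oplus(q-1)}$. Filter $k[J]$ by the powers of the ideal of this point. The filtration is $G$-stable and finite in each weight, and the associated graded module is $S(\lie^\vee)^{\ox(q-1)}$. So $k[J]_w$ has a good filtration. The three other factors have one as well. Hence so does their tensor product, and it is acyclic.
\end{proof}

By the proof, the terms of this complex are invariants of modules with a good filtration. Their dimensions can therefore be read off from characters.

\begin{Co}
Let $V=k^n$, with $n$ arbitrary. Let $F$ and $F'$ be strict polynomial functors such that $F(V)$ has a Weyl filtration and $F'(V)$ has a good filtration. There are natural isomorphisms:
\[
\begin{aligned}
\Ext^*_{GL_n}(F^{(r)}V,F'^{(r)}V)&\cong
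\HH^*_d\Hom_{GL_n}\bigl(\St\ox F^{(r)}V,\ \St\ox F'^{(r)}V\ox k[J]\bigr),\\
\Ext^*_{GL_n}(F^{(r)}V,F'V)&\cong
\HH^*_d\Hom_{GL_n}\bigl(\St\ox F^{(r)}V,\ \St\ox F'V\ox k[J]\bigr).
\end{aligned}
\]
\end{Co}
\begin{proof}
Take first $M=\Hom(FV,F'V)$ and $N=k$, then $M=(FV)^\vee$ and $N=F'V$.
\end{proof}

\subsection{Cohomology of arbitrary functors}
Jets also give a finite complex for any two functors, with no hypothesis on filtrations. Let $T$ be the diagonal torus of $GL_n$, and let $U$ be the group of lower unitriangular matrices.

\begin{Pro}
Let $F$ and $F'$ be homogeneous strict polynomial functors of degree $m$, let $V=k^n$, and choose $r$ such that $q>m$. There is a natural isomorphism
\[
\Ext^*_{GL_n}(FV,F'V)\cong\HH^*_d\Bigl(\bigl(\Hom(FV,F'V)\ox k[J(U)]\bigr)^T\Bigr).
\]
The space on which $d$ acts is finite dimensional. For $n\geq m$, the left hand side is $\Ext^*_\sP(F,F')$.
\end{Pro}
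\begin{proof}
Put $M=\Hom(FV,F'V)$. Restriction to a Borel subgroup is an isomorphism in cohomology \cite[II.4.7]{jantzen}, so $\HH^*(GL_n,M)=\HH^*(U,M)^T$.

Expand characters of $T$ on the simple roots. For those which occur in $M$, all coefficients have absolute value at most $m$. For those which occur in $k[U]$, all coefficients have one and the same sign. Hence each character which occurs in the kernel of $k[U]^{\ox i}\to k[U_r]^{\ox i}$ has a coefficient of absolute value at least $q$. So the cobar complexes of $U$ and of $U_r$, with coefficients in $M$, have the same $T$-invariants.

Now apply Theorem \ref{main:Th} to $U$. The resolution used in its proof is $T$-equivariant, and taking $T$-invariants is exact. The resulting space is finite dimensional because $T$ acts on the generators of $k[J(U)]$ through roots of the same sign. The last assertion is \cite[Corollary 3.13]{FS}.
\end{proof}

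\appendix
\section{}

\subsection{Free modules over a truncated polynomial algebra}
\begin{Le}\label{free:Le}
\begin{enumerate}
\item An $A$-module is $d$-free if, and only if, $\Ker d=\Img d^{p-1}$. In this case, $\Ker d^{p-1}=\Img d$ as well. In particular, $d$-freeness can be tested after an extension of the field.
\item Direct sums and direct summands of $d$-free modules are $d$-free. If two terms of a short exact sequence are $d$-free, so is the third.
\item If $X$ is $d$-free, then so is $X\ox Y$ for every $A$-module $Y$.
\end{enumerate}
\end{Le}
\begin{proof}
Every module over $k[d]/(d^p)$ is a direct sum of Jordan blocks. This gives (1). It also shows that free, projective and injective modules coincide, whence (2). For (3), the augmentation ideal of $kA$ is nilpotent, so $Y$ has a finite filtration with trivial layers. Then $X\ox Y$ has a finite filtration whose layers are sums of copies of $X$.
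\end{proof}

\subsection{Good filtrations}\label{good:appendix}
Let $G$ be as in Theorem \ref{twist:Th}. A good filtration is a filtration whose layers are induced modules $\nabla(\lambda)$. A module has a Weyl filtration when its dual has a good one. The Steinberg module is $\St=\nabla((q-1)\rho)$, where $\rho$ is the half sum of the positive roots; for $GL_n$ one takes $\rho=(n-1,\dots,1,0)$ instead. We used the following results.
\begin{enumerate}
\item A module with a good filtration has no higher $G$-cohomology. Direct summands and tensor products of such modules have a good filtration \cite[II.4.13, II.4.16, II.4.21]{jantzen}.
\item The symmetric algebra $S(\lie^\vee)$ has a good filtration \cite[\S 4]{AJ}, \cite[II.4.22]{jantzen}.
\item The module $\St$ is absolutely simple and projective over $G_r$, and it is self-dual up to a character of $G$ \cite[II.3.18, II.10.2]{jantzen}.
\item There is an isomorphism $\St\ox\nabla(\lambda)^{(r)}\cong\nabla((q-1)\rho+q\lambda)$ \cite[II.3.19]{jantzen}. Hence $\St^\vee\ox M^{(r)}$ has a good filtration whenever $M$ has one.
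\end{enumerate}

\end{document}
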